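# Nilpotent Kähler groups of class three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth complex projective surfaces whose fundamental groups are torsion-free nilpotent of class 3 and of class 4. This answers Campana's 1995 question on nilpotent Kähler groups, and disproves the two-step nilpotency conjecture in its original, compact form.

## 1. Introduction

Campana [Ca] asked whether a torsion-free nilpotent fundamental group of a compact Kähler manifold can have class greater than two; see also Carlson–Toledo [CT]. The expectation that it cannot is the compact case of [Ro, Conjecture 1]. Torsion must be discounted, since every finite group is a Kähler group.

The previously known results are as follows.

- Non-abelian examples go back to Sommese–Van de Ven [SV], Campana [Ca] and Carlson–Toledo [CT]. They have class two. So do the fundamental groups of Collino's open surfaces, whose mixed Hodge structure was computed by Arimatsu [Ar].
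- The two-step bound holds, up to finite index, for aspherical varieties [Ro] and for special quasi-projective varieties [CDHP, JL].
- It fails for non-compact varieties. Polevoy and Rogov [PR] found an affine surface whose fundamental group is virtually of class 3, and they report quasi-projective examples of higher class due to Shimoji. Their paper, of November 2026, records the compact case as open.

We settle the compact case. Write $\gamma_1\Gamma=\Gamma$ and $\gamma_{i+1}\Gamma=[\Gamma,\gamma_i\Gamma]$.

**Theorem A.** *Let $n\ge2$ and $r\ge1$. For infinitely many $d$ there is a smooth complex projective surface whose fundamental group $\Gamma$ is torsion-free nilpotent, of class exactly $3$ if $r=1$ and exactly $4$ if $r\ge2$. The groups $\gamma_i\Gamma/\gamma_{i+1}\Gamma$, for $i=1,2,3,4$, have ranks*
$$2n+2nr(d-1),\qquad r(d-1)+\binom{2nr}{2},\qquad 2nr^2,\qquad \binom r2 .$$
*For $r\ge 2$ the group $\Gamma$ is not metabelian.*

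Finite-index subgroups of $\Gamma$ have the same Malcev Lie algebra, hence the same class and derived length. So $\Gamma$ is not virtually two-step nilpotent. We do not decide whether classes $\ge5$ occur.

Theorem A follows from a general construction. For an abelian group $M$, let $M^d_0\subset M^d$ be the subgroup of tuples with sum zero. We write $\operatorname{Tot}L$ for the total space of a vector bundle $L$.

**Theorem B.** *Let $A$ be an abelian variety of dimension $n\ge2$, let $H=\pi_1(A)$, and let $L$ be a very ample line bundle on $A$. Let $Y$ be a smooth connected variety with a finite surjective morphism to $\operatorname{Tot}L$. Let $\delta:Y\to A$ be the projection, and put $G=\pi_1(Y)$ and $N=\ker(\delta_*:G\to H)$. Assume:*

1. *the general fibre of $\delta$ is connected, and every fibre contains only finitely many critical points of $\delta$;*
2. *$N$ is free abelian.*

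*Then for infinitely many $d\ge3$ there are a smooth projective surface $S$ and a homomorphism $f=(f_1,\dots,f_d):\Gamma=\pi_1(S)\to G^d$ with the following properties. The maps $\delta_*f_i:\Gamma\to H$ are equal and surjective. Their kernel $\Delta$ is a central extension*
$$1\to\Lambda^2N\to\Delta\xrightarrow{\,f\,}N^d_0\to1,\qquad [x,y]=\sum_{i=1}^d f_i(x)\wedge f_i(y).\tag{1}$$

In our application $G$ has class two, but $H$ acts non-trivially on $N$. The induced action on $\Lambda^2N$ produces commutators of length three and four.

**Method and credit.** We choose a divisor of large degree $d$ on each curve $\delta^{-1}(a)$ and order its points. Thus $S$ is a Galois closure.

The group $\Delta$ is Liedtke's group $\widetilde{\mathcal K}(N,d)$. Liedtke [Li] obtained such groups as quotients of fundamental groups of affine Galois closures of generic projections, and suggested Galois closures as a route to large nilpotency class. Amram–Teicher–Vishne [ATV] report a group of class 3 of this kind, where the class is that of the whole group, with no reduction modulo torsion.

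Our trace argument in §4.4 is of the type used in [BPS]. Section 3 is related to the study of products of curves in [DPS]. Section 5 adapts the join construction behind the class-two examples [SV, Ca, CT].

## 2. Topological tools

We use the following form of the Bertini and Lefschetz theorems [GM, Part II, §§1.1–1.2].

**(L)** *Let $V$ be a smooth connected variety and $\phi:V\to\mathbb P^M$ a morphism with finite fibres, not necessarily proper. Let $\Pi$ be the intersection of $c$ general hypersurfaces of the same degree. If $\dim V-c\ge1$, then $\phi^{-1}(\Pi)$ is smooth and connected of dimension $\dim V-c$. If $\dim V-c\ge2$, then $\pi_1(\phi^{-1}(\Pi))\to\pi_1(V)$ is an isomorphism.*

Let $p:E\to B$ be a holomorphic map of complex manifolds, with $B$ connected. Write $F_b=p^{-1}(b)$ and $E_W=p^{-1}(W)$. Call $p$ a *generic bundle* if there is a set $B^\circ\subset B$, the complement of a proper analytic subset, such that $E^\circ=E_{B^\circ}$ is dense in $E$ and is a topological fibre bundle over $B^\circ$ with connected fibres. A dominant morphism of smooth connected varieties with connected general fibre is a generic bundle, with $B^\circ$ Zariski open [Ve, Corollary 5.1].

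**Lemma 1** (Nori [No, Lemma 1.5]). *Suppose a generic bundle has local sections at all points outside an analytic subset of codimension $\ge2$ in $B$. Then for $b\in B^\circ$ the sequence $\pi_1F_b\to\pi_1E\to\pi_1B\to1$ is exact.*

*Proof.* The sequence is exact over $B^\circ$, and the maps $\pi_1E^\circ\to\pi_1E$ and $\pi_1B^\circ\to\pi_1B$ are onto. The kernel of the second is normally generated by meridians of divisors. Local sections lift these to loops that are contractible in $E$. So the first kernel maps onto the second, and a diagram chase finishes the proof. ∎

The next lemma is an elementary substitute for a homotopy sequence involving $\pi_2B$; compare [Sh].

**Lemma 2.** *Let $p:E\to B$ be a generic bundle and a surjective submersion. Assume that the universal cover of $B$ is a vector space. Let $R_b\subset\pi_1F_b$, for $b\in B^\circ$, be normal subgroups preserved by parallel transport. Suppose that $B$ is covered by open sets $W$ such that*
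$$\ker(\pi_1F_b\to\pi_1E_W)\subset R_b\quad\text{for all }b\in W\cap B^\circ.\tag{2}$$
*Then (2) holds for $W=B$.*

*Proof.* Pull everything back to the universal cover of $B$. This does not change the kernel in question. Consider bounded open boxes $W$ in real linear coordinates. By Lemma 1, $\pi_1F_b\to\pi_1E_W$ is onto.

Call $W$ *good* if (2) holds. Since $W\cap B^\circ$ is connected, this can be tested at one point $b$. It means that the quotient map $\pi_1F_b\to\pi_1F_b/R_b$ factors through $\pi_1E_W$.

Suppose a box $W$ is the union of two overlapping good boxes $W_1,W_2$. Take $b\in W_1\cap W_2\cap B^\circ$. The two homomorphisms $\pi_1E_{W_i}\to\pi_1F_b/R_b$ agree on $\pi_1E_{W_1\cap W_2}$, because this group is a quotient of $\pi_1F_b$. By van Kampen's theorem, $W$ is good.

Repeated subdivision and the Lebesgue number lemma show that every bounded box is good. Every null-homotopy lies over a bounded box. ∎

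## 3. Fibres of Abel–Jacobi maps

Let $\bar C$ be a smooth connected projective curve of genus $g$, and let $\mathfrak m\neq 0$ be an effective divisor on it. Put $C=\bar C\setminus\operatorname{supp}\mathfrak m$, $\pi=\pi_1(C)$ and $w=2g+\deg\mathfrak m$.

Let $J$ be the generalized Jacobian of modulus $\mathfrak m$. It is the group of degree-zero divisors on $C$, modulo divisors of functions congruent to $1$ modulo $\mathfrak m$. It is a connected commutative algebraic group of dimension $g+\deg\mathfrak m-1<w$. The Abel–Jacobi map $\alpha:C\to J$ identifies $\pi^{\rm ab}$ with $\pi_1J$, and the invariant one-forms on $J$ with $H^0(K_{\bar C}+\mathfrak m)$ [Se, Chapter V].

Define
$$\alpha_d:C^d\to J,\quad \alpha_d(y)=\sum\alpha(y_i),\qquad K_d=\ker\big(\pi^d\xrightarrow{\ \rm sum\ }\pi^{\rm ab}\big).$$
Let $E_d\subset C^d$ be the open set where $\alpha_d$ is a submersion, and put $d_1=2w+2$.

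**Lemma 3.** *For $d\ge d_1$, every fibre $F$ of $\alpha_d$ is nonempty, normal and irreducible. Its smooth locus is $F^{\rm reg}=F\cap E_d$. Moreover $\pi_1E_d=\pi^d$.*

*Proof.* Let $D$ be a divisor on $C$ of degree $\ell\ge w$. By Riemann–Roch, the functions in $H^0(\bar C,D)$ congruent to $1$ modulo $\mathfrak m$ form a nonempty affine space of dimension $\ell-\dim J$. So all fibres of $\operatorname{Sym}^\ell C\to J$ are affine spaces of this dimension. In particular this map and $\alpha_\ell$ are flat and surjective.

At a critical point $y$ of $\alpha_d$, some nonzero form in $H^0(K_{\bar C}+\mathfrak m)$ vanishes at every $y_i$. So $y$ has fewer than $w$ distinct coordinates, and the critical locus has dimension $<w$. Its codimension is therefore at least two, both in $C^d$ and in each fibre. Hence $\pi_1E_d=\pi^d$, and $F$ is a normal local complete intersection with smooth locus $F\cap E_d$.

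It remains to show that $F$ is connected. A connected component $F_0$ maps onto the affine space $F/\mathfrak S_d$. Since $\alpha_{d-w}$ is onto, this affine space contains a divisor with a point of multiplicity at least $w$. So $F_0$ contains a point fixed by the permutation group $\mathfrak S_I$ of some set $I$ of $w$ indices, and $\mathfrak S_I$ preserves $F_0$.

The map $F/\mathfrak S_I\to C^{d-w}$ is a base change of $\operatorname{Sym}^wC\to J$, so it is open and surjective with connected fibres. Thus $F/\mathfrak S_I$ is connected, and $F_0=F$. ∎

**Proposition 4.** *For $d\ge4d_1$ and every fibre $F$ of $\alpha_d$, the map $\pi_1F^{\rm reg}\to\pi^d$ is an isomorphism onto $K_d$.*

*Proof.* Assume at first only that $d\ge3d_1$. Consider subsets $I\subset\{1,\dots,d\}$ with $d_1\le|I|\le d-d_1$. Let $\alpha_I:E_I\to J$ be the map $\alpha_{|I|}$ in the coordinates indexed by $I$. It is a fibre bundle over a dense Zariski open set $J_I\subset J$.

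Call $x\in C^d$ *generic* if $x_I\in E_I$ and $\alpha_I(x_I)\in J_I$ for every such $I$. Every fibre $F$ contains generic points, because it is irreducible and maps onto each $C^I$. For generic $x\in F$ put
$$F_I(x)=\{y:\ y_{I^c}=x_{I^c},\ y_I\in E_I,\ \alpha_I(y_I)=\alpha_I(x_I)\}\subset F^{\rm reg}.$$

*Step 1: generators.* The projection $\{y\in F:y_I\in E_I\}\to C^{I^c}$ is a base change of $E_I\to J$, so Lemma 1 applies to it. Its source is a dense Zariski open subset of $F^{\rm reg}$. Hence
$$\pi_1F_I(x)\to\pi_1(F^{\rm reg},x)\to\pi^{I^c}\to1\tag{3}$$
is exact.

Choose disjoint sets $I_1,I_2$ of size $d_1$. By (3), $\pi_1F^{\rm reg}$ maps onto $\pi^{I_1}\times\pi^{I_2}$. It is therefore generated by the kernels of its projections to the two factors. By (3) again, it is generated by the images of $\pi_1F_{I_1^c}(x)$ and $\pi_1F_{I_2^c}(x)$.

*Step 2: the general fibre.* Write $E=E_d$, and let $J^\circ$ be a dense Zariski open set over which $E\to J$ is a fibre bundle. Every point of $J$ has a ball neighbourhood $W$ with a holomorphic section $\sigma:W\to E$ whose values are generic points. Put $W^\circ=W\cap J^\circ$ and take $b\in W^\circ$. The section gives
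$$\pi_1E_{W^\circ}=\pi_1F_b^{\rm reg}\rtimes\pi_1W^\circ.$$
For each $I$, the spaces $F_I(\sigma(b'))$ form a fibre bundle with section over the whole ball $W$. So $\pi_1W^\circ$ acts trivially on the image of $\pi_1F_I(\sigma(b))$. By Step 1 the product is direct.

The kernel of $\pi_1E_{W^\circ}\to\pi_1E_W$ is normally generated by one meridian for each irreducible divisor in $E_W\setminus E_{W^\circ}$. Since $E\to J$ is a submersion with all fibres connected, these divisors are the preimages of the irreducible divisors in $W\setminus W^\circ$. Their meridians can thus be chosen in $\sigma(W^\circ)$.

Consequently the projection $\pi_1E_{W^\circ}\to\pi_1F_b^{\rm reg}$ factors through $\pi_1E_W$. So $\pi_1F_b^{\rm reg}\to\pi_1E_W$ is injective. By Lemma 2 with $R_b=1$, the map $\pi_1F_b^{\rm reg}\to\pi^d$ is injective for all $b\in J^\circ$. Its image is $K_d$ by Lemma 1.

*Step 3: every fibre.* Let $d\ge4d_1$, let $x\in F$ be generic, and take $|I|=d-d_1$. By Step 2, $\pi_1F_I(x)$ maps isomorphically onto $K_{|I|}\subset\pi^I$. The result follows by comparing (3) with the exact sequence $1\to K_{|I|}\to K_d\to\pi^{I^c}\to1$. ∎

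## 4. Proof of Theorem B

### 4.1. A family of divisors

Let $t\in H^0(Y,\delta^*L)$ be the tautological section, and let $e$ be the degree of $Y\to\operatorname{Tot}L$. Compactify $\operatorname{Tot}L$ to a $\mathbb P^1$-bundle over $A$, and let $\bar\delta:\bar Y\to A$ be its normalization in the function field of $Y$. Let $\infty$ be the pullback to $\bar Y$ of the section at infinity. It is a relatively ample Cartier divisor with complement $Y$.

Put $\mathcal A_j=\bar\delta_*\mathcal O(j\infty)$. The graded module $\bigoplus_{j\ge0}\mathcal A_j\otimes L^j$ is finitely generated over $\operatorname{Sym}(L\oplus\mathcal O)$. Since $L$ is very ample, there is an integer $c\ge1$ such that $\mathcal A_j\otimes L^{j+c-1}$ is globally generated for every $j\ge0$.

The general fibre $\bar C$ of $\bar\delta$ is a smooth connected curve. Put $P=\infty|_{\bar C}$ and $\mathfrak m=cP$. Choose an even $j$ so large that $\mathcal O(\frac j2\infty)$ is relatively very ample, and that with
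$$m=j+c,\qquad d=me,$$
we have $d\ge4d_1$. This is possible because $d_1$ depends only on the genus of $\bar C$ and on $\deg\mathfrak m=ce$.

Let $\varphi_1,\dots,\varphi_k$ be a basis of $H^0(A,\mathcal A_j\otimes L^{m-1})$, and put $B=\operatorname{Tot}(L^{\oplus k})$. A point $\lambda=(\lambda_1,\dots,\lambda_k)\in B$ over $a\in A$ defines an $L_a^m$-valued function on the curve $Y_a$:
$$s_\lambda=t^m+\sum_i\lambda_i\varphi_i.$$
Together these form a section of $L^m(m\infty)$ on $\bar Y\times_AB$. It has no zero at infinity, because $j<m$. So its zero scheme is a divisor in the smooth variety $Y\times_AB$ which is proper and affine over $B$. It is therefore finite and flat over $B$. Setting $\lambda=0$ shows that its degree is $d$.

We obtain a morphism $B\to\operatorname{Sym}^dY$. Define the reduced variety
$$X=\{(\lambda,y_1,\dots,y_d)\in B\times Y^d:\ y_1+\dots+y_d\text{ is the cycle of zeros of }s_\lambda\}.$$
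Then $X\to B$ is finite, and $X/\mathfrak S_d=B$ as topological spaces.

Let $Y^s\subset Y$ be the locus where $\delta$ is smooth. By hypothesis 1 and generic smoothness, $Y^s\to A$ is onto and $Y\setminus Y^s$ has codimension at least two. So $\pi_1Y^s=G$. The variety $Y^{[2]}=Y^s\times_AY^s$ is smooth and connected.

Let $X^\circ\subset X$ be the open set where $X\to A$ is smooth and all $y_i$ lie in $Y^s$.

### 4.2. Two fibrations

**Lemma 5.**

*(a) The variety $X^\circ$ is connected and maps onto $A$. For general $a$, with $C=Y_a$ and $\pi=\pi_1C$, the map $\pi_1X^\circ_a\to\pi^d$ is an isomorphism onto $K_d$.*

*(b) The map $q=(y_1,y_2):X^\circ\to Y^{[2]}$ satisfies the hypotheses of Lemma 1.*

*Proof.* Trivialize $L_a$. As $\lambda$ runs over $B_a$, the function $s_\lambda$ runs over $t^m+V_a$, where $V_a$ is the image of the fibre of $\mathcal A_j$ in $\mathcal O(Y_a)$.

For general $a$ we have $V_a=H^0(\bar C,jP)$. If $D$ is the zero divisor of $t^m$ on $C$, then $s_\lambda/t^m$ runs over $1+H^0(\bar C,D-\mathfrak m)$. So the zero divisors of the $s_\lambda$ make up exactly one fibre of $\operatorname{Sym}^dC\to J$. It follows that $X_a$ is the product of a fibre $F$ of $\alpha_d$ with an affine space.

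By generic flatness and reducedness, $X_a^\circ$ is the product of $F^{\rm reg}$ with that affine space. Proposition 4 gives its fundamental group. Since $X^\circ\to A$ is smooth with connected general fibre, $X^\circ$ is connected.

Now let $a$ be arbitrary. The space $V_a$ contains all quadrics in a projective embedding of $\bar Y_a$. It therefore maps onto the functions on any subscheme of $Y_a$ of length at most three.

Take distinct points $y_1,y_2\in Y_a^s$, and a general $s\in t^m+V_a$ vanishing at both. Its zeros at $y_1,y_2$ are simple. By Bertini's theorem its other zeros are simple and avoid the finite set $Y_a\setminus Y_a^s$. So $X\to B$ is étale over any $\lambda$ with $s_\lambda=s$, and we get a point of $X^\circ$ above $(y_1,y_2)$. Since $V_a$ separates $y_1$ and $y_2$, the map $q$ is a submersion there. In particular $X^\circ\to A$ is onto, which proves (a).

For general $a$, the map $F\to C^2$ is a base change of $\alpha_{d-2}$. By Lemma 3, all its fibres are irreducible and contain points where it is a submersion. Hence the general fibre of $q$ is connected, and $q$ also has local sections at the general point of the diagonal of $Y^{[2]}$. The remaining points have codimension at least two. ∎

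### 4.3. An upper bound for the fundamental group

Choose a general base point $x\in X^\circ$, lying over $a\in A$, and put $\Gamma=\pi_1(X^\circ,x)$. Join the $d$ coordinates of $x$ to a base point of $C=Y_a$ by paths in $C$. The projections $y_i$ then define homomorphisms $f_i:\Gamma\to G$, all inducing the same map to $H$.

By Lemmas 1 and 5(a), $\Gamma\to H$ is onto, and there is a surjection
$$\rho:K_d\to\Delta:=\ker(\Gamma\to H).$$
By Lemma 1 for $Y^s\to A$, the map $\pi\to N$ is onto. Let $R$ be its kernel. Then $f\rho$ is the restriction of $\pi^d\to N^d$, so $f(\Delta)=N_0^d$.

For $u\in\pi$, let $u^{(i)}\in\pi^d$ have $u$ in position $i$ and $1$ elsewhere.

**Lemma 6.** *The kernel of $\rho$ contains $[R,\pi]^d$ and the elements $u^{(i)}(u^{(l)})^{-1}$, for $u\in R$ and $i\ne l$.*

*Proof.* We first show that for $u\in R$ the loop $(u,1)$ in $C\times C$ is contractible in $Y^{[2]}$.

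For general $b\in A$, let $R_b\subset\pi_1Y_b$ consist of the loops $u$ such that $u\times\{y\}$ is contractible in $Y^{[2]}$. This condition does not depend on $y\in Y_b$. The $R_b$ are normal subgroups preserved by parallel transport.

Suppose $Y^s\to A$ has a section $\sigma$ over an open set $W$. If $u$ is contractible in $Y^s_W$, then applying the map $y\mapsto(y,\sigma(\delta y))$ shows that $u\in R_b$. So Lemma 2 applies to $Y^s\to A$ and gives $R\subset R_a$, as claimed.

Let $u\in R$. By the claim, $\rho(u,1,u^{-1},1,\dots,1)$ lies in the kernel of $q_*$. By Lemmas 1 and 5(b), it is represented by a loop in the fibre of $q$ through $x$. That loop gives an element of $K_d$ whose first two coordinates are trivial. Dividing by it, we find an element
$$\kappa=(u,1,u_3,\dots,u_d)\in\ker\rho.$$
All $u_i$ lie in $R$, because $f\rho(\kappa)=1$.

For $h\in\pi$, the commutator of $\kappa$ with $(h,h^{-1},1,\dots,1)\in K_d$ is $[u,h]^{(1)}$. So this element lies in $\ker\rho$. The same argument applies to any pair of indices. Hence $[R,\pi]^d\subset\ker\rho$.

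The transposition $(12)$ acts on $X^\circ$ and preserves $X^\circ_a$. Apply it to a loop representing $\kappa$, and move the base point back to $x$ along a path in $X_a^\circ$. We get an element of $\ker\rho$ whose coordinates are conjugate to those of $(1,u,u_3,\dots,u_d)$. Conjugation acts trivially on $R/[R,\pi]$, so $(1,u,u_3,\dots,u_d)\in\ker\rho$. Dividing $\kappa$ by this element gives $(u,u^{-1},1,\dots,1)\in\ker\rho$. The other pairs of indices are treated in the same way. ∎

Let $\Omega=\ker f=\rho(K_d\cap R^d)$. By Lemma 6, $\Omega$ is central in $\Delta$. Moreover, for $(u_1,\dots,u_d)\in K_d\cap R^d$ we have
$$\rho(u_1,\dots,u_d)=\rho\big((u_1\cdots u_d)^{(1)}\big),\qquad u_1\cdots u_d\in[\pi,\pi].$$
Since $N=\pi/R$ is abelian, the commutator defines a surjection $\Lambda^2N\to[\pi,\pi]/[R,\pi]$. Composing it with $z\mapsto\rho(z^{(1)})$ gives a surjection $\varepsilon:\Lambda^2N\to\Omega$. Commutators in $K_d$ are computed coordinatewise, so
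$$[z,z']=\varepsilon\Big(\sum_if_i(z)\wedge f_i(z')\Big)\qquad(z,z'\in\Delta).\tag{4}$$

### 4.4. The projective surface and the lower bound

The sections of $L$, together with the coordinates $\lambda_1,\dots,\lambda_k$, embed $B$ in projective space. The image is a cone over $A$ with its vertex $\mathbb P^{k-1}$ removed.

Let $\Pi$ be a general linear subspace of codimension $n+k-2$. Since $n\ge2$, it misses the vertex. So $\Pi\cap B$ is projective, and so is its preimage in $X$. By (L), its preimage $S^\circ$ in $X^\circ$ is a smooth connected surface with $\pi_1S^\circ\cong\Gamma$.

Let $S$ be a resolution of the closure of $S^\circ$ in $X$ which is an isomorphism over $S^\circ$. Then $S$ is a smooth projective surface, and $\Gamma'=\pi_1S$ is a quotient of $\Gamma$. The map $f$ factors through $\Gamma'$, because $S$ maps to $X$. Let $\Delta',\Omega'\subset\Gamma'$ be the images of $\Delta,\Omega$.

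**Lemma 7.** *The composite $\varepsilon':\Lambda^2N\to\Omega\to\Omega'$ is injective.*

*Proof.* A tilde denotes base change to the universal cover of $A$. Then $\pi_1\tilde Y=N$ and $\pi_1\tilde S=\Delta'$. The quotient $\tilde X/\mathfrak S_d=\tilde B$ is a vector bundle over $\mathbb C^n$, hence contractible.

Let $\xi\in\operatorname{Hom}(\Lambda^2N,\mathbb Q)=H^2(N,\mathbb Q)$, and regard it as a class on $\tilde Y$. Then
$$\sum_iy_i^*\xi\ \in\ H^2(\tilde X,\mathbb Q)^{\mathfrak S_d}=H^2(\tilde B,\mathbb Q)=0.$$
Pull this identity back to $\tilde S$. The map $H^2(\Delta',\mathbb Q)\to H^2(\tilde S,\mathbb Q)$ is injective. So the class $\eta=\sum_i\operatorname{pr}_i^*\xi\in H^2(N_0^d,\mathbb Q)$ pulls back to zero on $\Delta'$.

The central extension $1\to\Omega'\to\Delta'\to N^d_0\to1$ gives an exact sequence
$$\operatorname{Hom}(\Omega',\mathbb Q)\to H^2(N^d_0,\mathbb Q)\to H^2(\Delta',\mathbb Q).$$
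Up to sign, its first map is composition with the commutator pairing. Hence there is a homomorphism $\chi:\Omega'\to\mathbb Q$ with $\eta(f(z),f(z'))=\chi([z,z'])$ for all $z,z'\in\Delta'$.

Given $\nu,\nu'\in N$, choose $z,z'$ with $f(z)=(\nu,-\nu,0,\dots,0)$ and $f(z')=(\nu',0,-\nu',0,\dots,0)$. By (4),
$$\xi(\nu\wedge\nu')=\chi\varepsilon'(\nu\wedge\nu').$$
So every $\xi$ factors through $\varepsilon'$. Since $\Lambda^2N$ is free abelian, $\varepsilon'$ is injective. ∎

Thus both surjections $\Lambda^2N\to\Omega\to\Omega'$ are isomorphisms. The kernel of $\Gamma\to\Gamma'$ lies in $\Omega$, so $\pi_1S=\Gamma$. Formula (4) becomes (1). Since $j$ can be arbitrarily large, Theorem B is proved. ∎

## 5. Construction of the varieties $Y$

Let $A$ be any abelian variety of dimension $n\ge2$, and let $L$ be a symmetric very ample line bundle on it. Let $\omega=c_1(L^2)$, a nondegenerate alternating form on $H=\pi_1A$.

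**Proposition 8.** *For every $r\ge1$ there is a variety $Y$ satisfying the hypotheses of Theorem B, with the following properties. The group $G$ has a central subgroup $U\cong\mathbb Z^r$ with $G/U$ abelian. Moreover $N=(H\otimes U)\oplus U$, and $v\in H$ acts on $N$ by*
$$v(h\otimes u)=h\otimes u+\omega(v,h)\,u,\qquad v(u)=u.\tag{5}$$

We need a version of Bertini's theorem that applies to all fibres at once.

**Lemma 9.** *Let $V\subset\mathbb P^M$ be locally closed, and smooth of relative dimension $p$ over a variety of dimension $b$. Take $c\le p$ general forms of degree at least $2b+1$. Then each fibre contains at most $b$ common zeros at which the differentials of the forms along the fibre are linearly dependent.*

*Proof.* Tuples of $b+1$ distinct points in one fibre form a variety of dimension at most $b+(b+1)p$. Forms of degree at least $2b+1$ have independent first jets at $b+1$ distinct points. At each point, vanishing with dependent differentials has codimension $c+(p-c+1)=p+1$. Since $(b+1)(p+1)>b+(b+1)p$, general forms admit no such tuple. ∎

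*Proof of Proposition 8.*

*Step 1: a Heisenberg bundle.* On $A\times A$ put $L_i=\operatorname{pr}_i^*L^2$ and $\sigma_\pm(x,y)=x\pm y$. Since $L$ is symmetric,
$$\sigma_+^*L\otimes\sigma_-^*L\cong L_1\otimes L_2.$$
Let $\bar T\to A\times A$ be the $\mathbb P^1$-bundle whose tautological line bundle $\mathcal M$ has direct image $L_1\oplus L_2$. Let $D_1,D_2$ be its two distinguished sections, so that
$$\mathcal M|_{D_i}=L_i,\qquad \mathcal M^2(-D_1-D_2)=L_1\otimes L_2.$$
Put $T=\bar T\setminus(D_1\cup D_2)$. The sections of $\mathcal M$ map $\bar T$ onto the join of two copies of $A$ in disjoint linear spaces. This map embeds $T$ and contracts each $D_i$ onto a copy of $A$.

Regard $\bar T$ and $T$ as fibre bundles over $A$ through $\sigma_-$. The group $G_1=\pi_1T$ is a central extension of $H\oplus H$ by $\mathbb Z$. For a suitable choice of generator, its commutator pairing is
$$((x,y),(x',y'))\mapsto\omega(x,x')-\omega(y,y').$$
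The kernel $N_1$ of $G_1\to H$ is the preimage of the diagonal, on which this pairing vanishes. So $N_1\cong H\oplus\mathbb Z$ is abelian. Conjugating by a lift of $(v,0)$ shows that $v\in H$ acts by $(h,z)\mapsto(h,z+\omega(v,h))$.

*Step 2: finite covers of $\operatorname{Tot}L$.* On $\bar T\times_A\operatorname{Tot}L$, the tautological section $t$ is a section of $\sigma_-^*L$. For $\theta\in H^0(A,L)$, the product $t\,\sigma_+^*\theta$ is therefore a section of $\mathcal M^2$ vanishing along $D_1\cup D_2$. Let $\Phi$ be the morphism to projective space defined by
$$H^0(\bar T,\mathcal M^2)\ \oplus\ t\,\sigma_+^*H^0(A,L).$$
It embeds $V=T\times_A\operatorname{Tot}L$: the first summand embeds $T$, and the second recovers the fibre coordinate $t$. It maps the complement of $V$ onto two copies of $A$.

Let $Z$ be the preimage under $\Phi$ of the intersection of $n+1$ general hypersurfaces of degree $2n+3$. This intersection misses both copies of $A$. So $Z$ is contained in $V$ and is proper over $\operatorname{Tot}L$.

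Apply Lemma 9 to $V\to\operatorname{Tot}L$, which has relative dimension $n+1$. It shows that $Z\to\operatorname{Tot}L$ has finite fibres, so this map is finite.

Now apply Lemma 9 to $V\to A$. It shows that $Z\to A$ is smooth of relative dimension one at all but finitely many points of each fibre $Z_a$. Since $Z_a\to L_a$ is finite, we conclude:

$(*)$ For every $a\in A$, the map $Z\to\operatorname{Tot}L$ is étale at all but finitely many points of $Z_a$.

*Step 3: fibre products.* Put $Y_0=\operatorname{Tot}L$. Define inductively
$$Y_i=Y_{i-1}\times_{\operatorname{Tot}L}Z_i,$$
where $Z_i$ is a general choice of $Z$. Each $Y_i$ is finite over $\operatorname{Tot}L$ and satisfies $(*)$.

Suppose $Y_{i-1}$ is smooth and connected of dimension $n+1$. Then $V_i=Y_{i-1}\times_AT$ is smooth and connected of dimension $2n+2$, and is finite over $V$. Its subvariety $Y_i$ is cut out by $n+1$ general hypersurfaces. By (L), $Y_i$ is smooth and connected of dimension $n+1$, and
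$$\pi_1Y_i=\pi_1V_i=\pi_1Y_{i-1}\times_HG_1.$$
The second equality holds because $V_i\to Y_{i-1}$ is pulled back from the bundle $T\to A$, and $\pi_2A=0$. By dimension, $Y_i\to\operatorname{Tot}L$ is onto.

For general $a$, apply (L) in the same way to $(V_i)_a=(Y_{i-1})_a\times T_a$. By induction, $(Y_i)_a$ is connected for general $a$ and general equations.

So $Y=Y_r$ satisfies hypothesis 1 of Theorem B. Its fundamental group $G$ is the $r$-fold fibre product of $G_1$ over $H$, and $N=N_1^r$. The remaining assertions follow from Step 1. ∎

## 6. Proof of Theorem A

Apply Theorem B to the variety of Proposition 8. The resulting group $\Gamma$ is torsion-free, because it is an iterated extension of the free abelian groups $H$, $N_0^d$ and $\Lambda^2N$.

Let $\gamma\in\Gamma$ have image $v\in H$. Conjugation by $\gamma$ acts on $N^d_0$ by $v$ in every coordinate. The commutators in (1) generate $\Lambda^2N$, since $d\geq 3$. So $\gamma$ acts on $\Lambda^2N$ by $\Lambda^2v$. Define normal subgroups
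$$\Gamma_2=f^{-1}(U^d_0)\ \supset\ \Gamma_3=N\wedge U\ \supset\ \Gamma_4=\Lambda^2U,$$
the last two lying in $\Lambda^2N$.

**These subgroups form a central series.** Since $H$ and $G/U$ are abelian, $[\Gamma,\Gamma]\subset\Gamma_2$. Formula (5) gives
$$[\Gamma,\Lambda^2N]\subset\Gamma_3,\qquad[\Gamma,\Gamma_3]\subset\Gamma_4,\qquad[\Gamma,\Gamma_4]=1.$$
It remains to show that $[\Gamma,\Gamma_2]\subset\Gamma_3$.

Use bars for quotients by $\Gamma_3$. By (1), $\bar\Gamma_2$ is central in $\bar\Delta$. It is torsion-free, being an extension of $U_0^d$ by $\Lambda^2(N/U)$. For $\gamma\in\Gamma$, the formula $D_\gamma(z)=[\gamma,z]$ therefore defines a homomorphism $\bar\Delta\to\bar\Gamma_2$. It factors through $N^d_0$, and $f(D_\gamma z)=(v-1)f(z)$.

Let $\gamma'\in\Gamma$ have image $v'$. Since $[\gamma,\gamma']\in\Gamma_2$, the actions of $\gamma$ and $\gamma'$ on $\bar\Delta$ commute. This says that $D_\gamma D_{\gamma'}=D_{\gamma'}D_\gamma$. Evaluate both sides on $h\otimes\mathbf u\in N_0^d$, where $h\in H$ and $\mathbf u\in U^d_0$. By (5), in additive notation,
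$$\omega(v',h)\,D_\gamma(\mathbf u)=\omega(v,h)\,D_{\gamma'}(\mathbf u).$$
If $v\ne0$, take $h=v$ and choose $v'$ with $\omega(v',v)\ne0$. Then $D_\gamma(\mathbf u)=0$. If $v=0$, then $\gamma\in\Delta$, and again $D_\gamma(\mathbf u)=0$. So $[\Gamma,\Gamma_2]\subset\Gamma_3$.

Therefore $\gamma_i\Gamma\subset\Gamma_i$ for $i=2,3,4$, and $\gamma_5\Gamma=1$.

**These inclusions have finite index.** The group $\gamma_2\Gamma$ contains $[\Delta,\Delta]=\Lambda^2N$. By (5), its image in $U_0^d$ contains every element $\omega(v,h)\mathbf u$. So it has finite index in $\Gamma_2$.

Let $u\in U$ and $\nu\in N$. By (1), lifts of $(u,-u,0,\dots,0)$ and $(\nu,0,-\nu,0,\dots,0)$ have commutator $u\wedge\nu$. Hence $[\gamma_2\Gamma,\Delta]\subset\gamma_3\Gamma$ has finite index in $N\wedge U$. Likewise $[\gamma_2\Gamma,\gamma_2\Gamma]\subset\gamma_4\Gamma$ has finite index in $\Lambda^2U$.

The group $N\wedge U$ is nonzero for every $r\ge1$, and $\Lambda^2U$ is nonzero exactly when $r\ge2$. So $\Gamma$ has class $3$ for $r=1$. For $r\ge2$ it has class $4$ and is not metabelian. The ranks in Theorem A are those of $\Gamma/\Gamma_2$, $\Gamma_2/\Gamma_3$, $\Gamma_3/\Gamma_4$ and $\Gamma_4$. ∎
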